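\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title{Ancient solutions of superlinear heat equations\\ beyond the Sobolev exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for $p>5$ every ancient solution of $u_t=\Delta u+|u|^p$ on a compact Riemannian manifold, of any dimension, is constant in space. On every compact three--manifold this Liouville property holds if and only if $p\neq5$. The main tool is a universal local energy estimate for nonnegative solutions with $p>5$.
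\end{abstract}

\section{Introduction}

Let $(M,g)$ be a complete $n$--dimensional Riemannian manifold. We ask for which exponents $p>1$ a solution of
\begin{equation}\label{eq}
u_t=\Delta u+|u|^p
\end{equation}
that has existed for an infinite time must solve the ODE $u'=|u|^p$. The terminology is that of Castorina and Mantegazza~\cite{CM}.

\begin{defn}
A solution of~\eqref{eq} on $M\times(-\infty,T)$ is {\em ancient}, and it is {\em eternal} if $T=+\infty$. It is {\em trivial} if it depends only on time.
\end{defn}

Liouville theorems for such solutions are the source of universal bounds and of the description of blow--up. Let $p_S=\frac{n+2}{n-2}$ be the Sobolev exponent ($p_S=\infty$ if $n\leq2$). Castorina and Mantegazza proved that ancient solutions are trivial when $M$ is compact, $\Ric>0$ and $p<\frac{n(n+2)}{(n-1)^2}$. This range comes from the Euclidean Liouville theorem of Bidaut--V\'eron~\cite{BV}, through the rescaling method of~\cite{PQS}. Quittner~\cite{Q21} later extended the Euclidean theorem to all $p<p_S$, which is also the range proposed in~\cite{CMS} for manifolds with $\Ric\geq0$. The rescaling method cannot go further, since for $p\geq p_S$ there are positive static solutions in $\R^n$ and local universal $L^\infty$ bounds are false.

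We show that triviality nevertheless holds above a second threshold, which does not depend on the dimension.

\begin{thm}\label{main}
Let $p>5$. On every compact Riemannian manifold, all ancient solutions of~\eqref{eq} are trivial. More generally, if $N$ is compact, all ancient solutions on $N\times\R^d$ are trivial if and only if $d\leq2$.
\end{thm}

Nothing is assumed on the curvature, nor on the sign, growth or symmetry of the solution, nor on its energy
$$
E(u)=\int_M\Bigl(\frac{|\nabla u|^2}{2}-\frac{|u|^{p+1}}{p+1}\Bigr).
$$
At the Sobolev exponent, on the other hand, triviality fails on every manifold of dimension $n\geq3$ in the class considered in~\cite[Theorem~1.2]{CM}.

\begin{thm}\label{critical}
Let $M$ be compact, $n\geq3$ and $p=p_S$. If $n=3$ or $\Ric>0$, there is a positive nontrivial ancient solution. Its energy is bounded and $\max_Mu(\cdot,t)\to+\infty$ as $t\to-\infty$.
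\end{thm}

Taking products with a three--manifold, we see that Theorem~\ref{main} is false for $p=5$ in each dimension $n\geq3$. In dimension three the problem is completely solved.

\begin{cor}\label{three}
Let $M$ be any compact three--manifold and $p>1$. All ancient solutions of~\eqref{eq} are trivial if and only if $p\neq5$.
\end{cor}

For $n\geq4$ and $p_S<p<5$ our answer is partial: we determine the exponents for which nontrivial ancient solutions {\em of bounded energy} can exist (Theorem~\ref{bounded}), and leave open the case of unbounded energy.

Theorem~\ref{main} rests on the following local estimate, which we believe to be new also for the flat metric.

\begin{thm}\label{energy}
Let $p>5$ and let $g$ be a metric on $B_2\subset\R^n$ with
\begin{equation}\label{adm}
\tfrac12\,\mathrm{Id}\leq(g_{ij})\leq2\,\mathrm{Id},\qquad|\partial g_{ij}|\leq1.
\end{equation}
Every nonnegative solution of~\eqref{eq} in $B_2\times(-4,4)$ satisfies
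$$
\int_{-1}^1\int_{B_1}\bigl(u^{p+1}+|\nabla u|^2+u_t^2\bigr)\leq C(n,p).
$$
\end{thm}

In the Euclidean supercritical theory, bounds of this kind are deduced from the monotonicity formula of Giga and Kohn~\cite{GK}, with constants depending on the initial energy; see~\cite{CDZ,BS,Sou}. An ancient solution has no initial energy, and the known classification results concern special classes, such as the radial solutions studied in~\cite{PQ}. The closest earlier work is that of Wang and Wei~\cite{WW1,WW2} (see also~\cite{MT}), who analyzed sequences of solutions with bounded energy and used Marstrand's theorem to exclude concentration when $k=\frac{2(p+1)}{p-1}$ is not an integer.

Here the energy may diverge, and the number $5$ arises from a comparison of two parabolic dimensions. Positivity confines the concentration to a set of dimension less than $n$. The Pohozaev identity forces the normalized energy to spread over a set of dimension at least $n+2-\lfloor k\rfloor$. These two facts are incompatible when $k<3$, that is, when $p>5$. The second one is a parabolic form of the principle that the rank of a matrix measure with controlled divergence bounds its dimension from below~\cite{AS,ADHR}. The idea of combining the Pohozaev identity with the integral bounds given by positivity goes back, for subcritical elliptic systems, to Serrin and Zou~\cite{SZ}.

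The dimension estimate is proved in Section~\ref{conc}. In Section~\ref{est} we iterate it to obtain Theorem~\ref{energy}, and deduce a decay estimate on manifolds of slow volume growth. Theorem~\ref{main} follows in Section~\ref{triv}, and Theorem~\ref{critical} is proved in Section~\ref{nontriv}.

\bigskip

{\em Manifolds are smooth, connected, complete and have no boundary, and solutions are classical. Bounded geometry means a positive lower bound on the injectivity radius and bounds on the curvature tensor and its derivatives. On such manifolds ancient solutions are nonnegative, by~\cite[Theorem~2.6]{CM}, so we only consider nonnegative solutions. Integrals are taken with respect to the Riemannian measure, $\partial$ is the coordinate gradient in space, and}
$$
a=\frac2{p-1},\qquad k=\frac{2(p+1)}{p-1}=2+2a.
$$

\section{Concentration}\label{conc}

In this section $p>1$ is arbitrary. For $z=(x,t)\in\R^n\times\R$ let $Q_r(z)=B_r(x)\times(t-r^2,t+r^2)$ and $Q_r=Q_r(0)$. These cylinders are the balls of the distance $\max\{|x-x'|,|t-t'|^{1/2}\}$, denoted by $\dist$. Besicovitch's covering theorem holds for this distance~\cite{Itoh}, hence so do the usual differentiation theorems for Radon measures.

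A {\em local solution} is a nonnegative solution of~\eqref{eq} in a cylinder, for a smooth metric satisfying~\eqref{adm}. Along a sequence of local solutions the metric may vary. If $r\leq1$, the rescaled function $r^au(x+r\,\cdot\,,t+r^2\,\cdot\,)$ is again a local solution, and the quantity
$$
\Theta(Q_r(z))=r^{2a-n}\iint_{Q_r(z)}u^{p+1}
$$
is invariant under rescaling.

Let $e=\frac12|\nabla u|^2-\frac1{p+1}u^{p+1}$. If the function $\varphi$ and the vector field $X$ have compact support in space, multiplying~\eqref{eq} by $u\varphi$, $u_t\varphi$ and $\langle X,\nabla u\rangle$ gives
\begin{gather}
\frac{d}{dt}\int\frac{u^2}2\varphi=\int\frac{u^2}2(\varphi_t+\Delta\varphi)+\int\bigl(u^{p+1}-|\nabla u|^2\bigr)\varphi,\label{id1}\\
\frac{d}{dt}\int e\varphi=\int\bigl(e\varphi_t-u_t^2\varphi-u_t\langle\nabla u,\nabla\varphi\rangle\bigr),\label{id2}\\
\int\bigl(e\dv X-\langle\nabla_{\nabla u}X,\nabla u\rangle\bigr)=\int u_t\langle X,\nabla u\rangle.\label{id3}
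\end{gather}
For a Lipschitz function $0\leq\zeta\leq1$ with compact support in space--time, set $\omega_\zeta=|\zeta_t|+|\nabla\zeta|^2$. The multipliers $u\zeta^2$ and $u_t\zeta^2$ yield
\begin{equation}\label{cacc}
\iint|\nabla u|^2\zeta^2\leq C\iint\bigl(u^{p+1}\zeta^2+u^2\omega_\zeta\bigr),\qquad
\iint u_t^2\zeta^2\leq C\iint\bigl(|\nabla u|^2+u^{p+1}\bigr)\omega_\zeta.
\end{equation}
We also need a standard consequence of positivity (see~\cite{MP}):
\begin{equation}\label{Lq}
\iint u^q\zeta^{aq}\leq C(p,q)\iint\omega_\zeta^{aq/2}\qquad\text{for }p-1<q<p.
\end{equation}
To prove it, multiply~\eqref{eq} by $(u+\delta)^{q-p}\zeta^{aq}$, absorb the mixed gradient term by Young's inequality and let $\delta\to0$. This gives $\iint u^q\zeta^{aq}\leq C\iint u^{q-p+1}\zeta^{aq-2}\omega_\zeta$, and H\"older's inequality concludes. Formulas~\eqref{id1}--\eqref{Lq} hold on any manifold.

The first lemma is a version of the known $\eps$--regularity theorem (compare~\cite{CDZ,WW2}). We prove it because our metrics are not flat.

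\begin{lem}\label{epsreg}
Let $u_j$ be local solutions in $Q_2$.
\begin{itemize}
\item[(i)] If $\iint_{Q_2}u_j^{p+1}\to0$, then $u_j\to0$ uniformly in $Q_{1/2}$. In particular, there is $\eps_0(n,p)>0$ such that $\iint_{Q_2}u^{p+1}\leq\eps_0$ implies $u\leq1$ in $Q_{1/2}$.
\item[(ii)] If $\iint_{Q_2}u_j^{p+1}$ is bounded and $u_j+|\nabla u_j|$ is uniformly bounded for $t\leq0$, then $u_j(z_j)$ is bounded for every sequence $z_j\to0$.
\end{itemize}
\end{lem}

\begin{proof}
{\em Step 1.} Let $u$ be a local solution in $Q_2$ and set
$$
h(t)=\int_{B_{3/2}}\bigl(u^2+u^{p+1}+|\nabla u|^2+u_t^2\bigr),\qquad\eta=\int_{-9/4}^{9/4}h\,dt.
$$
Fix $z_0=(x_0,t_0)\in Q_1$, let $\tau=t_0-t\in(0,1]$ and $\varrho^2=g_{il}(x_0)(x-x_0)^i(x-x_0)^l$. With a cut--off function $\chi$ supported in $B_{1/2}(x_0)$ and equal to $1$ on $B_{1/4}(x_0)$, define
$$
G=\chi\,\tau^{-n/2}\exp(-\varrho^2/4\tau),\qquad Y=-\nabla\varrho^2/4\tau.
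$$
By~\eqref{adm}, $\nabla^2\varrho^2=2g+O(\varrho)$ and $|\nabla\varrho^2|^2=4\varrho^2+O(\varrho^3)$. Where $\varrho\leq\tau^{5/12}$ we have $\varrho/\tau+\varrho^3/\tau^2\leq2\tau^{-3/4}$, and elsewhere the Gaussian decays faster than any power of $\tau$. Hence
$$
|G_t+\Delta G|+\Bigl|\nabla^2G-\Bigl(Y\otimes Y-\frac g{2\tau}\Bigr)G\Bigr|\leq C\tau^{-3/4}G+C,\qquad|\nabla G-YG|\leq C.
$$
Consider
$$
P=\tau^{1+a}\int u^{p+1}G,\qquad J=\tau^{1+a}\int|\nabla u|^2G,\qquad I=\tau^a\int u^2G,
$$
their sum $Z$, and the Giga--Kohn energy $\mathcal E=\frac J2-\frac P{p+1}+\frac a4I$. Let $V=u_t+\langle Y,\nabla u\rangle$, let a prime denote $d/dt$, and write $\approx$ for equality up to $O(\tau^{-3/4}Z+\tau^ah)$. From~\eqref{id1} and the equation,
$$
\frac{I'}2\approx\frac1\tau\Bigl(P-J-\frac a2I\Bigr),\qquad\tau^a\int uVG\approx\frac{P-J}\tau.
$$
From~\eqref{id2} and~\eqref{id3}, with $\varphi=G$ and $X=\nabla G$,
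$$
\tau^{1+a}\frac d{dt}\int eG\approx\frac J{2\tau}-\tau^{1+a}\int V^2G.
$$
Since $\frac{1+a}{p+1}=\frac a2$, these relations give $\mathcal E'\approx-\tau^{1+a}\int(V-\frac{au}{2\tau})^2G$. Moreover, $P-J-\frac a2I+\frac{p+3}2\mathcal E$ is a combination of $P,J,I$ with positive coefficients. Thus there are $c\in(0,1/4]$ and $\tau_0>0$, depending only on $n$ and $p$, such that for $\tau\leq\tau_0$
$$
\mathcal E'\leq C\tau^{-3/4}Z+C\tau^ah,\qquad\tau I'\geq cZ-(p+3)\mathcal E-C\tau^{1+a}h.
$$
Set $H=\mathcal E-\tau^{c/2}I$. After decreasing $\tau_0$, it follows that
$$
H'\leq(p+3)\tau^{c/2-1}H+C\tau^ah,\qquad(\tau^{c/2}I)'\geq-(p+3)\tau^{c/2-1}H-C\tau^{c/2+a}h.
$$
Regard these quantities as functions of $\tau$. By Gronwall's lemma, $H(\tau)\leq CZ(\tau_1)+C\tau_1^a\eta$ for $\tau\leq\tau_1\leq\tau_0$. We then integrate the second inequality up to time $t_0$, where $\tau^{c/2}I$ vanishes because $u$ is locally bounded, and obtain
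\begin{equation}\label{mono}
I(\tau)\leq CZ(\tau_1)+C\tau_1^a\eta\qquad\text{for }0<\tau\leq\tau_1\leq\tau_0.
\end{equation}

{\em Step 2.} Suppose that $Q_\rho(z)\subset Q_1$ and $\rho^au(z)\geq\beta^a$, with $0<\beta\leq1$. Let $z_0$ maximize $(\rho-\dist(\cdot,z))^au$ in $Q_\rho(z)$ and set $r=\frac\beta2u(z_0)^{-1/a}$. Then $2r\leq\rho-\dist(z_0,z)$, so $u\leq2^au(z_0)$ in $Q_r(z_0)$. The solution rescaled from this cylinder is at most $1$ in $Q_1$ and equals $(\beta/2)^a$ at the origin. By the interior H\"older estimate, the function $I$ centered at $z_0$ satisfies
\begin{equation}\label{lower}
I(\tau)\geq c(n,p,\beta)>0\qquad\text{for some }\tau\leq\min\{\rho^2,\tau_0/2\}.
\end{equation}

In case (i), $\eta_j\to0$ by~\eqref{cacc}. For each center we can choose $\tau_1\in(\tau_0/2,\tau_0)$ with $Z(\tau_1)\leq C\eta_j$. If $u_j$ did not tend to zero uniformly in $Q_{1/2}$, then~\eqref{lower}, with $\rho=1/2$ and a fixed $\beta$, would contradict~\eqref{mono}. In case (ii), $\eta_j$ is bounded. If $u_j(z_j)\to\infty$ along a subsequence, use~\eqref{lower} with $\beta=1$ and $\rho=u_j(z_j)^{-1/a}$. The centers tend to $0$, so for any fixed $\tau_1$ and large $j$ the right side of~\eqref{mono} is at most $C\tau_1^a$. For small $\tau_1$ this is a contradiction.
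\end{proof}

We come to the dimension estimate. It is essential that the normalizing constants $m_j$ are allowed to diverge.

\begin{prop}\label{dim}
Let $u_j$ be local solutions in $Q_2$ and let $m_j>0$ satisfy
$$
\iint_{Q_2}u_j^{p+1}=O(m_j),\qquad\iint_{Q_2}u_j^2=o(m_j).
$$
Suppose that $m_j^{-1}u_j^{p+1}\,dV_{g_j}dt$ converges weakly to a measure $\mu$ in $Q_2$, and let $\ell=\min\{n,\lfloor k\rfloor\}$. If $s<n+2-\ell$, then $\mu(Q_r(z))=o(r^s)$ as $r\to0$, for $\mu$--almost every $z$.
\end{prop}

\begin{proof}
We identify densities with measures and pass to subsequences freely. The metrics converge uniformly to some $g$. By~\eqref{cacc}, the measures $m_j^{-1}(u_j^{p+1}+|\nabla u_j|^2+(\partial_tu_j)^2)$ converge to a Radon measure $\nu$. Integrating~\eqref{id1} in time, we see that $m_j^{-1}|\nabla u_j|^2\rightharpoonup\mu$. Consequently
$$
m_j^{-1}e_j\rightharpoonup\mu/k,\qquad m_j^{-1}\partial u_j\otimes\partial u_j\rightharpoonup A\mu,
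$$
where $A$ is a bounded field of nonnegative symmetric matrices and $Ag^{-1}$ has trace $1$. The eigenvalues of $Ag^{-1}$ are nonnegative, so at most $\ell$ of them equal $1/k$. Hence
$$
S=\mathrm{Id}-kAg^{-1}\quad\text{has rank at least }n-\ell.
$$
For $\varphi\in C^\infty_c(Q_2)$, we pass to the limit in~\eqref{id3}, with $X=\varphi\,\partial/\partial x^i$, and in~\eqref{id2}. The Christoffel symbols are bounded, so
\begin{equation}\label{limit}
\Bigl|\int S\,\partial\varphi\,d\mu\Bigr|\leq C\int|\varphi|\,d\nu,\qquad
\Bigl|\int\varphi_t\,d\mu\Bigr|\leq C\int\bigl(|\varphi|+|\partial\varphi|\bigr)\,d\nu.
\end{equation}

Now, $\mu$--almost every $z$ is a Lebesgue point of $S$ with respect to $\mu$ and satisfies $\nu(Q_r(z))=O(\mu(Q_r(z)))$. Suppose that the conclusion fails at such a point and choose a positive $s'\in(s,n+2-\ell)$. Then $r^{-s'}\mu(Q_r(z))$ is unbounded as $r\to0$. Fix a small $r_0$ and pick $r_i\in[1/i,r_0]$ at which this function is at least half its supremum over $[1/i,r_0]$. We have $r_i\to0$ and
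$$
\mu(Q_{Rr_i}(z))\leq2R^{s'}\mu(Q_{r_i}(z))\qquad\text{for }1\leq R\leq r_0/r_i.
$$
Dilate $Q_{r_i}(z)$ onto $Q_1$ and divide $\mu$ by $\mu(Q_{r_i}(z))$. The resulting measures subconverge to a measure $\mu_\infty$ on $\R^n\times\R$ with
$$
\mu_\infty(\overline Q_1)\geq1,\qquad\mu_\infty(Q_R)\leq2R^{s'}\quad\text{for }R\geq1.
$$
When~\eqref{limit} is written in the dilated variables for a fixed test function, both right sides become $O(r_i)$. Therefore $S(z)\,\partial\mu_\infty=0$ and $\partial_t\mu_\infty=0$ in the sense of distributions. This means that $\mu_\infty$ is invariant under translations in time and along the row space of $S(z)$. For large $R$, the cylinder $Q_R$ contains at least $cR^{n-\ell+2}$ disjoint translates of $\overline Q_1$ in these directions, which contradicts $s'<n+2-\ell$.
\end{proof}

For bounded energies we recover the absence of concentration at noninteger $k$, found in the Euclidean setting in~\cite{WW1,WW2}.

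\begin{cor}\label{vanish}
Suppose that $k$ is not an integer between $3$ and $n$. If $u_j$ are local solutions, bounded in $L^{p+1}(Q_2)$ and tending to $0$ in $L^1(Q_2)$, then $u_j\to0$ locally uniformly in $Q_2$.
\end{cor}

\begin{proof}
By interpolation $u_j\to0$ in $L^2$, so Proposition~\ref{dim} applies, with $m_j=1$, to any limit $\mu$ of the measures $u_j^{p+1}$. Since $k>2$, the hypothesis gives $\ell<k$, that is, $n-2a<n+2-\ell$. If $\mu\neq0$, there is then a point $z$ in its support with $\mu(Q_r(z))=o(r^{n-2a})$. For a small $r$ and all large $j$, Lemma~\ref{epsreg}(i) gives $u_j\leq r^{-a}$ in $Q_{r/2}(z)$. Hence $\mu(Q_{r/2}(z))=0$, a contradiction. Thus $\mu=0$, and we conclude by Lemma~\ref{epsreg}(i).
\end{proof}

\section{Energy and decay estimates}\label{est}

In this section $p>5$. Then $2<k<3$, so Corollary~\ref{vanish} applies and Proposition~\ref{dim} holds for every $s<n$. We take
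$$
s=n-a/2.
$$
Let $N_0=N_0(n)$ be such that any cylinder of radius $2r$ can be covered by $N_0$ cylinders of radius $r/2$ centered in it, and set $\kappa=2^{n+3}N_0$. Given a local solution $u$, we call $Q_r(z)$ {\em doubling} if $r\leq1$, $u$ is defined and bounded in $Q_{2r}(z)$, and
$$
\iint_{Q_{2r}(z)}u^{p+1}\leq\kappa\iint_{Q_r(z)}u^{p+1}.
$$
A doubling cylinder of large energy contains many smaller ones.

\begin{lem}\label{branch}
There is $\Lambda=\Lambda(n,p)\geq2$ with the following property. If $Q_r(z)$ is doubling and $\Theta(Q_r(z))\geq\Lambda$, there are finitely many doubling cylinders $Q_{r_i}(z_i)$, with $r_i\leq r/2$, such that the cylinders $Q_{2r_i}(z_i)$ are disjoint subsets of $Q_{2r}(z)$ and
$$
\Theta(Q_{r_i}(z_i))\geq\Lambda^{-1}\Theta(Q_r(z)),\qquad\sum_ir_i^s\geq2r^s.
$$
\end{lem}

\begin{proof}
Suppose that the statement fails for $\Lambda=j$, for every integer $j\geq2$. After rescaling, the counterexamples are local solutions $u_j$ for which $Q_1$ is doubling and $m_j=\iint_{Q_1}u_j^{p+1}\geq j$. By H\"older's inequality, $\iint_{Q_2}u_j^2\leq Cm_j^{2/(p+1)}=o(m_j)$. Along a subsequence we get a measure $\mu$ as in Proposition~\ref{dim}, with $\mu(\overline Q_1)\geq1$.

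For $\mu$--almost every $z\in\overline Q_1$ there are arbitrarily small $r<1/10$ such that
\begin{equation}\label{good}
\mu(\overline Q_{2r}(z))<\kappa\,\mu(Q_r(z)),\qquad\mu(\overline Q_{10r}(z))\leq r^s/3.
\end{equation}
Indeed, the second condition holds for all small $r$, by Proposition~\ref{dim}. If the first failed for all small $r$, iterating along a dyadic sequence of radii whose cylinders have $\mu$--null boundary would give $\mu(Q_r(z))=O(r^{n+3})$. This can happen only on a $\mu$--null set, since the derivative of the Lebesgue measure with respect to $\mu$ is finite $\mu$--almost everywhere.

By Vitali's covering lemma there are disjoint cylinders $\overline Q_{2r_i}(z_i)\subset Q_2$ satisfying~\eqref{good}, such that the cylinders $\overline Q_{10r_i}(z_i)$ cover $\mu$--almost all of $\overline Q_1$. Then $\sum r_i^s\geq3$, and we keep a finite subfamily with $\sum r_i^s\geq2$. By the strict inequality in~\eqref{good}, for large $j$ each $Q_{r_i}(z_i)$ is doubling for $u_j$ and has $\Theta(Q_{r_i}(z_i))\geq c\,m_j$, with $c>0$ independent of $j$. As soon as $j>1/c$, this contradicts the choice of $u_j$.
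\end{proof}

\begin{proof}[Proof of Theorem~\ref{energy}]
For $z\in Q_{3/2}$ let $r(z)$ be one eighth of the distance from $z$ to the complement of $Q_{3/2}$. Since $u$ is bounded in $Q_{3/2}$, the number
$$
K=\sup_{z\in Q_{3/2}}\Theta(Q_{r(z)}(z))
$$
is finite. It suffices to show that $K\leq C(n,p)$. A covering then bounds $\iint_{Q_{5/4}}u^{p+1}$, and~\eqref{cacc} bounds the other two terms.

Choose $z$ and $r=r(z)$ with $\Theta(Q_r(z))\geq K/2$. For $z'\in Q_{2r}(z)$ we have $r/2\leq r(z')\leq2r$. As $n-2a>0$,
$$
\iint_{Q_{2r}(z)}u^{p+1}\leq N_0K(2r)^{n-2a}\leq\kappa\iint_{Q_r(z)}u^{p+1},
$$
so $Q_r(z)$ is doubling. We may assume $K\geq2\Lambda$. We build a tree with root $Q_r(z)$: a cylinder with $\Theta\geq\Lambda$ has as children those given by Lemma~\ref{branch}, and a cylinder with $\Theta<\Lambda$ is a leaf. The tree is finite, because radii at least halve at each step and a cylinder of radius $\rho$ has $\Theta\leq C\rho^k\sup_{Q_{3/2}}u^{p+1}$.

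Let $Q_{\rho_i}(z_i)$ be the leaves and let $m$ be the least depth of a leaf. The cylinders $Q_{2\rho_i}(z_i)$ are disjoint subsets of $Q_{2r}(z)$, and the lemma gives
\begin{equation}\label{tree}
\Lambda^{-m}K/2<\Lambda,\qquad\sum_i\rho_i^s\geq2^mr^s.
\end{equation}
Each leaf is doubling and has $1\leq\Theta<\Lambda$. The solution $v$ rescaled from a leaf thus satisfies $\iint_{Q_1}v^{p+1}\geq1$ and $\iint_{Q_2}v^{p+1}\leq\kappa\Lambda$. By Corollary~\ref{vanish}, $\iint_{Q_2}v\geq c(n,p)>0$. Take $q=p-1/2$, so that $n+2-aq=s$. By H\"older's inequality and scaling,
$$
\iint_{Q_{2\rho_i}(z_i)}u^q\geq c\rho_i^s.
$$
We sum over the leaves and apply~\eqref{Lq} with a cut--off function supported in $Q_{4r}(z)$:
$$
c\,2^mr^s\leq\iint_{Q_{2r}(z)}u^q\leq Cr^s.
$$
Hence $m\leq C(n,p)$, and the first inequality in~\eqref{tree} bounds $K$.
\end{proof}

\begin{cor}\label{harnack}
Let $p>5$. There are $\eps_1,C>0$, depending only on $n$ and $p$, such that every local solution in $Q_3$ satisfies
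\begin{itemize}
\item[(i)] $\sup_{Q_1}u\leq C\iint_{Q_2}u$, provided that $\iint_{Q_2}u\leq\eps_1$;
\item[(ii)] $\iint_{Q_1}u^{p+1}\leq C\iint_{Q_2}u^q$ for $1\leq q\leq p$.
\end{itemize}
\end{cor}

\begin{proof}
By Theorem~\ref{energy}, scaling and covering, $\iint_{Q_2}u^{p+1}\leq C$. If $\iint_{Q_2}u$ is small enough, Corollary~\ref{vanish} gives $u\leq1$ in $Q_{3/2}$. There $u_t\leq\Delta u+u$ and $u^{p+1}\leq u^q$. The first inequality gives (i), by the local maximum principle, and the second gives (ii). If instead $\iint_{Q_2}u>\eps_1$, then $\iint_{Q_2}u^q\geq c$ and (ii) follows from the energy bound.
\end{proof}

\begin{rem}
The weak Harnack inequality for supersolutions of the heat equation gives $\iint_{Q_2}u\leq Cu(0,5)$. Thus (i) is a Harnack inequality, $\sup_{Q_1}u\leq Cu(0,5)$, valid as soon as $u$ is small at the single point $(0,5)$. It fails for $p=5$ and $n\geq3$, as concentrated Talenti functions of three variables show.
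\end{rem}

We can now prove decay. The idea of using an energy bound to make $u_t$ small on large cylinders is taken from Quittner~\cite{Q16}.

\begin{prop}\label{decay}
Let $p>5$ and let $M$ have bounded geometry. Suppose that for some $d<\frac{2p}{p-1}$ all balls of radius $R\geq1$ have volume at most $CR^d$. Then for every $\eps>0$ there is $T_\eps$ such that each nonnegative solution on $M\times(-T_\eps,T_\eps)$ satisfies $u(\cdot,0)\leq\eps$.
\end{prop}

\begin{proof}
After a fixed dilation of $g$, normal coordinates of radius $3$ at any point satisfy~\eqref{adm}. Let $u_j$ be solutions on $M\times(-j,j)$ and let $x_j\in M$. We have to show that $u_j(x_j,0)\to0$.

Choose $q\in(p-1,p)$ with $aq>d$, and write $\mathcal C_R=B_R(x_j)\times(-R^2,R^2)$, with geodesic balls. Let $1\leq R\leq c\sqrt j$, where $c$ is small. We use~\eqref{Lq}, and then sum Corollary~\ref{harnack}(ii) over a covering by unit cylinders whose doubles have bounded overlap. The result is
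$$
\iint_{\mathcal C_R}\bigl(u_j^q+u_j^{p+1}\bigr)\leq CR^{d+2-aq}.
$$
Since $R^{-2}u^2\leq u^{p+1}+R^{-k}$ and $k>aq$, the inequalities~\eqref{cacc} give, for a smaller $c$,
$$
\iint_{\mathcal C_R}(\partial_tu_j)^2\leq CR^{d-aq}.
$$
Taking $R=c\sqrt j$, we see that the oscillation of $\beta_j(t)=\int_{B_2(x_j)}u_j(\cdot,t)$ on any fixed interval tends to zero. For fixed $R$, the mean of $\beta_j$ over $(-R^2,R^2)$ is at most $CR^{(d-aq)/q}$. As $R$ is arbitrary, $\beta_j\to0$ locally uniformly, and Corollary~\ref{harnack}(i) gives $u_j(x_j,0)\to0$.
\end{proof}

Translating in time, we get the following statement. It covers, for all $p>5$, the manifolds of bounded geometry with uniformly quadratic volume growth.

\begin{cor}\label{eternal}
Under the hypotheses of Proposition~\ref{decay}, every eternal solution vanishes identically, and every ancient solution satisfies
\begin{equation}\label{zero}
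\lim_{t\to-\infty}\sup_Mu(\cdot,t)=0.
\end{equation}
\end{cor}

\section{Triviality}\label{triv}

In~\cite{CM} triviality is deduced from~\eqref{zero} by a gradient estimate which requires $\Ric>0$. Poincar\'e's inequality does the same with no curvature assumption.

\begin{lem}\label{poinc}
Let $p>1$, let $N$ be compact and let $u$ be an ancient solution on $N\times\R^d$ satisfying~\eqref{zero}. Then, for all sufficiently negative times, $u$ does not depend on the point of $N$. If $d=0$, $u$ is trivial.
\end{lem}

\begin{proof}
For $y\in\R^d$ let $\bar u(y,t)$ be the mean of $u$ over $N$, and let $w(y,t)=\int_N(u-\bar u)^2$. If $\lambda_1$ is the first positive eigenvalue of $N$, then for sufficiently negative times
$$
w_t-\Delta_yw\leq-2\lambda_1w+2\int_N(u-\bar u)(u^p-\bar u^p)\leq-2\bigl(\lambda_1-p\sup u(\cdot,t)^{p-1}\bigr)w\leq-\lambda_1w.
$$
Since $w$ is bounded there, the maximum principle gives $w(\cdot,t)\leq C\exp(-\lambda_1(t-t'))$ for all $t'<t$, so $w=0$. The last claim follows from uniqueness on compact manifolds.
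\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $d\leq2$, Corollary~\ref{eternal} applies to $N\times\R^d$. For $d=0$ we conclude by Lemma~\ref{poinc}.

For $d=1,2$ the lemma shows that, up to some time, $u$ is a nonnegative ancient solution on $\R^d$. In these dimensions every exponent is subcritical, and for subcritical exponents all such solutions are trivial, by the theorems of Merle--Zaag~\cite{MZ} and Quittner~\cite{Q21}. Let $T_1$ be the supremum of the times up to which $u$ is constant in space, and suppose $T_1<T$. There is no sequence with $t_j\to T_1$ and $u(x_j,t_j)\to\infty$. Indeed, after a fixed rescaling around $(x_j,T_1)$, Theorem~\ref{energy} bounds the energy and Lemma~\ref{epsreg}(ii) applies. So $u$ is bounded for a short time after $T_1$, and uniqueness of bounded solutions contradicts the definition of $T_1$.

If $d\geq3$, then $p>\frac{d+2}{d-2}$ and $\R^d$ carries a positive radial static solution (see~\cite[Section~9]{QS}). It lifts to a nontrivial solution on $N\times\R^d$.
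\end{proof}

Under a bound on the energy, all exponents can be treated.

\begin{thm}\label{bounded}
Let $p>1$. There is a compact $n$--manifold carrying a nontrivial ancient solution with energy bounded above if and only if $p=\frac{j+2}{j-2}$ for an integer $j$ with $3\leq j\leq n$.
\end{thm}

\begin{proof}
For these exponents, lift the solution given by Theorem~\ref{critical} on the sphere $S^j$ to $S^j\times\mathbb T^{n-j}$. For any other exponent, $k$ is not an integer between $3$ and $n$. Let $u$ be ancient, with $E(u(t))\leq C$. Its mean satisfies $\bar u'\geq\bar u^p$, hence tends to zero as $t\to-\infty$. Moreover,
$$
\frac12\frac d{dt}\int_Mu^2=-2E(u)+\frac{p-1}{p+1}\int_Mu^{p+1}\geq-C+c\Bigl(\int_Mu^2\Bigr)^{\frac{p+1}2}.
$$
Thus $\int_Mu^2$ is bounded for $t<T-1$, as otherwise it would blow up before $T$. Integrating the identity, we bound $\iint u^{p+1}$ on time intervals of unit length. Corollary~\ref{vanish} now gives~\eqref{zero}, and Lemma~\ref{poinc} applies.
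\end{proof}

\begin{proof}[Proof of Corollary~\ref{three}]
The cases $p>5$ and $p=5$ are Theorems~\ref{main} and~\ref{critical}. For $p<5$ one argues as in~\cite{CM}. An ancient solution is bounded for $t<T-1$, since otherwise the rescaling argument of~\cite{PQS} would produce a positive eternal solution in $\R^3$, which is excluded by~\cite{Q21}. As its mean tends to zero, Lemmas~\ref{epsreg}(i) and~\ref{poinc} show that it is trivial.
\end{proof}

\section{Nontriviality}\label{nontriv}

We now assume the hypotheses of Theorem~\ref{critical}, so that $a=\frac{n-2}2$. Constants may depend on $M$. Our solution will be a Talenti bubble which is infinitely concentrated at $t=-\infty$ and slowly spreads out. In $\R^n$, $n\geq7$, concentrating ancient solutions were constructed by gluing in~\cite{SWZ}. We use instead energy inequalities and a shooting argument of Wa\.zewski type.

Let $W(x)=\bigl(1+\frac{|x|^2}{n(n-2)}\bigr)^{-a}$ and $\sigma=\int_{\R^n}|\nabla W|^2=\int_{\R^n}W^{p+1}$. By~\cite{CGS}, every positive solution of $\Delta V+V^p=0$ in $\R^n$ is obtained from $W$ by translation and scaling. For $\xi\in M$ and $r=d(\xi,\cdot)$ set $W_{\xi,\lambda}=\chi(r)\lambda^{-a}W(r/\lambda)$, where $\chi$ is a fixed cut--off function, equal to $1$ near $0$ and supported below the injectivity radius. Define
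$$
\mathcal B_\eps=\bigl\{w\geq0:\ \|w-W_{\xi,\lambda}\|_{H^1}<\eps\text{ for some }\xi\in M,\ 0<\lambda<\eps\bigr\},
$$
$$
P(w)=\int_M|w|^{p+1},\qquad D(w)=\frac\sigma n-E(w),\qquad F(w)=\|\Delta w+w^p\|_2.
$$
H\"older's inequality shows that
\begin{equation}\label{mass}
\|w\|_{L^2(B_\lambda(\xi))}\geq c\lambda\qquad\text{if $\lambda$ and $\|w-W_{\xi,\lambda}\|_{p+1}$ are small.}
\end{equation}
Hebey and Vaugon~\cite{HV} proved that, for some $B=B(M)$ and all $w\in H^1(M)$,
\begin{equation}\label{HV}
\sigma^{2/n}P(w)^{1-2/n}\leq\|\nabla w\|_2^2+B\|w\|_2^2.
\end{equation}
The function $\frac12\sigma^{2/n}P^{1-2/n}-\frac P{p+1}$ has maximum $\sigma/n$, at $P=\sigma$. Also, for smooth $w\geq0$ we have $\int w(\Delta w+w^p)=\frac2n(P-\sigma)+2D$. Therefore
\begin{equation}\label{two}
D\leq C(P-\sigma)^2+B\|w\|_2^2,\qquad\tfrac2n|P-\sigma|\leq\|w\|_2F+2|D|.
\end{equation}
Finally, subtracting the mean and using the Sobolev--Poincar\'e inequality, we get $P\leq CP^{2/n}\|\nabla w\|_2^2+C\|w\|_2^{p+1}$. So we can fix $\delta\in(0,\sigma/2)$ and $C_0$ such that
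\begin{equation}\label{coer}
E(w)\geq\tfrac14\|\nabla w\|_2^2-C_0\|w\|_2^{p+1}\qquad\text{if }w\in H^1(M),\ P(w)\leq2\delta.
\end{equation}
We always take $\eps$ so small that $|P-\sigma|\leq\delta$ on $\mathcal B_\eps$.

\begin{lem}\label{split}
Let $w_j\geq0$ be bounded in $H^1(M)$, with $P(w_j)\leq\sigma+\delta$. Suppose that $\lambda_j\to0$ and that $\lambda_j^aw_j(\exp_{\xi_j}(\lambda_j\,\cdot\,))$ converges weakly in $H^1_{\rm loc}(\R^n)$ to a nonzero solution of $\Delta V+V^p=0$. Then, for suitable new points $\xi_j$ and scales $\lambda_j\to0$,
$$
\tfrac14\|\nabla(w_j-W_{\xi_j,\lambda_j})\|_2^2+D(w_j)\leq C_0\|w_j\|_2^{p+1}+o(1).
$$
\end{lem}

\begin{proof}
The limit is smooth and positive, so after changing the centers and scales we may assume $V=W$. Let $h_j=w_j-W_{\xi_j,\lambda_j}$. As in~\cite{Str}, weak convergence and the Brezis--Lieb lemma give $P(h_j)=P(w_j)-\sigma+o(1)$ and $E(h_j)=-D(w_j)+o(1)$. Since $\|h_j\|_2=\|w_j\|_2+o(1)$, it remains to apply~\eqref{coer} to $h_j$.
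\end{proof}

\begin{lem}\label{trap}
For every small $\eps$ there is $\eta>0$ with the following property. If $u$ is a solution on $M\times[0,t_1]$ with $u(0)\in\mathcal B_\eta$, and $\|u(t)\|_2\leq\eta$, $|D(u(t))|\leq\eta$ for all $t$, then $u(t)\in\mathcal B_\eps$ for all $t$.
\end{lem}

\begin{proof}
Otherwise, take counterexamples $u_j$ with $\eta_j\to0$, and let $t_j>0$ be the first exit time from $\mathcal B_\eps$. Up to this time $u_j$ is bounded in $H^1$, and $\|u_j(t_j)-W_{\xi_j,\lambda_j}\|_{H^1}\leq2\eps$ for some $\xi_j$ and $\lambda_j<\eps$. By~\eqref{mass}, $\lambda_j\to0$ and the corresponding rescalings of $u_j(t_j)$ have a nonzero weak limit $V$, along a subsequence.

The integral $\iint(\partial_tu_j)^2$ is scale invariant and at most $2\eta_j$. If $t_j\geq\lambda_j^2$ along a subsequence, the rescaled solutions converge to $V$ in $L^2_{\rm loc}$ uniformly on a time interval of unit length, so $\Delta V+V^p=0$. If $t_j\leq\lambda_j^2$, then $\|u_j(t_j)-u_j(0)\|_2=o(\lambda_j)$. In this case $V$ is also the limit of the rescalings of $u_j(0)\in\mathcal B_{\eta_j}$, hence a translated and scaled copy of $W$. In both cases Lemma~\ref{split} gives $u_j(t_j)\in\mathcal B_\eps$ for large $j$, a contradiction.
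\end{proof}

The hypothesis on $M$ is used in the following inequality of \L ojasiewicz type.

\begin{lem}\label{loj}
There are $\eps,C_1>0$ such that $D(u)\leq C_1F(u)^2+C_1\|u\|_2^{p+1}$ for every smooth $u\in\mathcal B_\eps$.
\end{lem}

\begin{proof}
It suffices to prove such a bound along a subsequence of any sequence $u\in\mathcal B_\eps$ with $\eps\to0$ and $D>0$. We omit the index. Let $\xi,\lambda$ be as in the definition of $\mathcal B_\eps$, let $b$ be the mean of $u$, and set
$$
f=\Delta u+u^p,\qquad v=u-b,\qquad h=v-W_{\xi,\lambda}.
$$
Then $b\to0$ and $\|h\|_{H^1}\to0$. Since $\int u^p=\int f$, we have $b^p+\|\Delta v\|_1\leq CF$. By the bound on the Green function, $\|v\|_1\leq CF$, and $\|v\|_2\leq CF$ if $n=3$.

{\em Step 1.} By convexity, $P(v)\geq P(u)-(p+1)b\int u^p$. Applying~\eqref{HV} to $v$, we get $D\leq C(P(u)-\sigma)^2+C\|v\|_2^2+Cb\int u^p$. As $D\to0$, the second inequality in~\eqref{two} allows us to replace $(P(u)-\sigma)^2$ by $F^2$. It is therefore enough to prove
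\begin{equation}\label{goal}
\|v\|_2^2+b\int u^p\leq C\bigl(F^2+b^{p+1}\bigr).
\end{equation}

{\em Step 2.} We have
\begin{equation}\label{up}
u^p\leq C|v|\bigl(W_{\xi,\lambda}^{p-1}+|h|^{p-1}\bigr)+CF,\qquad W_{\xi,\lambda}^{p-1}\leq\frac{C\lambda^2}{(\lambda^2+r^2)^2}\leq\frac C{r^2}.
\end{equation}
For $\alpha\in\{1,3/2\}$, testing $-\Delta v=u^p-f$ with $r^{2\alpha}v$ gives
$$
\int|\nabla(r^\alpha v)|^2=\alpha^2\int r^{2\alpha-2}v^2+\int r^{2\alpha}v(u^p-f).
$$
By Sobolev's inequality $\int|h|^{p-1}(r^\alpha v)^2=o(1)\|r^\alpha v\|_{H^1}^2$, and this term can be absorbed. Hence
\begin{equation}\label{weight}
\|r^\alpha v\|_{H^1}^2+\int r^{2\alpha}\bigl(|\nabla v|^2+|v|^{p+1}\bigr)\leq C\int r^{2\alpha-2}v^2+CF^2.
\end{equation}

{\em Step 3.} Let $X=\chi(r)\,r\nabla r$, so that $\nabla X=\mathrm{Id}+O(r^2)$ on $M$. Set $\mathcal Xw=\langle X,\nabla w\rangle+\frac{\dv X}{p+1}w$. Then $\int u^p\mathcal Xu=0$, and integration by parts gives
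$$
-\int f\,\mathcal Xv=\mathcal Q+\frac b{p+1}\int u^p\dv X,
$$
where
$$
\mathcal Q=\int\Bigl(\langle\nabla_{\nabla v}X,\nabla v\rangle-\frac{\dv X}n|\nabla v|^2-\frac{\Delta\dv X}{2(p+1)}v^2\Bigr).
$$
By~\eqref{weight} with $\alpha=1$, the quantities $|\mathcal Q|$, $\|\mathcal Xv\|_2^2$ and $\int r^2|v|^{p+1}$ are at most $C(\|v\|_2^2+F^2)$. We apply Young's inequality to $\int f\mathcal Xv$ and to $b\int r^2u^p$ and find, for every $\theta>0$,
\begin{equation}\label{poho}
\mathcal Q+\frac n{p+1}\,b\int u^p\leq\theta\|v\|_2^2+C_\theta\bigl(F^2+b^{p+1}\bigr).
\end{equation}
This proves~\eqref{goal} if $\|v\|_2=O(F)$, in particular if $n=3$.

{\em Step 4.} There remains the case $n\geq4$, $\Ric>0$ and $F=o(\|v\|_2)$. By~\eqref{poho}, it suffices to show that $\mathcal Q\geq c\|v\|_2^2$. The functions $rv/\|v\|_2$ are bounded in $H^1$ and tend to zero in $L^1$, hence in $L^2$. By the Cauchy--Schwarz inequality and~\eqref{weight} with $\alpha=3/2$,
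\begin{equation}\label{small}
\int\bigl(rv^2+r^3|\nabla v|^2\bigr)=o(\|v\|_2^2).
\end{equation}
In the ball where $\chi=1$, the tensor $\nabla X$ is symmetric and fixes $\nabla r$, and $\dv X\leq n$ by Laplacian comparison. In normal coordinates $\dv X=n-\frac13\Ric_\xi(x,x)+O(r^3)$, so $\Delta\dv X=-\frac23\mathrm{Scal}(\xi)+O(r)$. If $\nabla^T$ is the part of the gradient orthogonal to $\nabla r$, it follows that
$$
\mathcal Q\geq(c-o(1))\|v\|_2^2-C\int_{\{\chi=1\}}r^2|\nabla^Tv|^2.
$$
To estimate the last integral, let $z$ be the function $\chi v$ minus its Euclidean spherical means, in normal coordinates at $\xi$. Then $\|z\|_2+\|r\,\partial z\|_2\leq C\|v\|_2$, and $\|z\|_{p+1}\leq C\|h\|_{p+1}\to0$. Hardy's inequality $\int r^2z_r^2\,dx\geq\frac{n^2}4\int z^2\,dx$, together with $n\geq4$, gives
\begin{align*}
c\int_{\{\chi=1\}}r^2|\nabla^Tv|^2&\leq\int_{\R^n}\bigl(r^2|\partial z|^2-nz^2\bigr)dx=\int_{\R^n}\partial(\chi v)\cdot\partial(r^2z)\,dx\\
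&=\int_Mr^2z\,(u^p-f)+o(\|v\|_2^2).
\end{align*}
In the last step we used~\eqref{small} and the fact that $g_{ij}-\delta_{ij}$, $1-\chi$ and $\chi'$ are $O(r^2)$. By~\eqref{up}, the last integral is at most
$$
CF\|z\|_2+C\|r^2W_{\xi,\lambda}^{p-1}\|_n\|z\|_{p+1}\|v\|_2+C\|h\|_{p+1}^{p-1}\|rz\|_{p+1}\|rv\|_{p+1}.
$$
This is $o(\|v\|_2^2)$, because $\|r^2W_{\xi,\lambda}^{p-1}\|_n\leq C\lambda\leq C\|v\|_2$, by~\eqref{up} and~\eqref{mass}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{critical}]
{\em Step 1: initial data.} There are smooth functions $\varphi_j\in\mathcal B_{1/j}$ such that
\begin{equation}\label{aubin}
\|\nabla\varphi_j\|_2^2\,P(\varphi_j)^{2/n-1}\leq\sigma^{2/n}-c\|\varphi_j\|_2^2.
\end{equation}
If $n\geq4$, take $W_{\xi,\lambda}$ with $\lambda$ small: by Aubin's expansion~\cite{Aubin}, the left side equals $\sigma^{2/n}-(c_n\mathrm{Scal}(\xi)+o(1))\|W_{\xi,\lambda}\|_2^2$, with $c_n>0$. If $n=3$, take $\varphi=W_{\xi,\lambda}+K\sqrt\lambda$ with $K$ large and fixed. Then $\|\nabla\varphi\|_2^2\leq\sigma+C\lambda$ and $P(\varphi)\geq\sigma+(cK-C)\lambda$, with $c,C$ independent of $K$, while $\|\varphi\|_2^2=O(\lambda)$.

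The maximum of $E(s\varphi_j)$ over $s\geq0$ is $1/n$ times the left side of~\eqref{aubin} raised to the power $n/2$. Fix $\eps,C_1$ as in Lemma~\ref{loj} and $\eta$ as in Lemma~\ref{trap}. We can then choose $0<\gamma<1/(8C_1)$ such that
$$
D(s\varphi_j)>\gamma\|s\varphi_j\|_2^2\qquad\text{for }0<s\leq2.
$$
Let $L=B+1$ and $\Phi(w)=D(w)-L\|w\|_2^2$. Define $s_j$ by $P(s_j\varphi_j)=\sigma$. Then $s_j\to1$, and $\Phi(s_j\varphi_j)<0$ by~\eqref{two}. For every fixed positive $s\neq1$, $\Phi(s\varphi_j)$ has a positive limit. Hence the component $(s_j^-,s_j^+)$ of $\{s:\Phi(s\varphi_j)<0\}$ containing $s_j$ shrinks to the point $1$. At its endpoints $\Phi$ vanishes and $P-\sigma$ has opposite signs.

{\em Step 2: confined solutions.} Fix a small $y_0\in(0,\eta)$ with
$$
Ly_0^2<\min\{\eta,\sigma/n\},\qquad(C_0+C_1)\,y_0^{p-1}\leq\gamma/2.
$$
For large $j$ and $s\in[s_j^-,s_j^+]$, let $u$ be the solution with initial datum $s\varphi_j\in\mathcal B_\eta$, and let $y(t)=\|u(t)\|_2$. Along the solution, $D'=F^2$ and $|y'|\leq F$. We say that $u$ is {\em confined} on $[0,t_1]$ if $\Phi\leq0$ and $y\leq y_0$ there. In that case $u(t)\in\mathcal B_\eps$, by Lemma~\ref{trap}, and the following four properties hold on $[0,t_1]$.

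\smallskip
(a) {\em $D>\gamma y^2$ and $D'\geq D/(2C_1)$.} As long as $D\geq\gamma y^2$, Lemma~\ref{loj} gives $F^2\geq D/(2C_1)>4\gamma^2y^2$. Then $(D-\gamma y^2)'\geq F(F-2\gamma y)>0$, so the initial inequality persists.

\smallskip
(b) {\em $y(t+\theta)\leq2y(t)$ for $0\leq\theta\leq1/(4L)$.} Indeed, $y(t+\theta)-y(t)\leq\sqrt{\theta D(t+\theta)}\leq y(t+\theta)/2$.

\smallskip
(c) {\em If $\Phi=0$ at some time, then $P\neq\sigma$ and $\Phi'>0$ at that time.} By~\eqref{two}, $|P-\sigma|\geq cy$ and then $F\geq c-2Ly$, with $c$ independent of $y_0$. If $y_0$ is small enough, $\Phi'\geq F(F-2Ly)>0$.

\smallskip
(d) {\em If $t_1\geq\theta>0$ and $D(t_1-\theta)\geq\beta>0$, then $\max u(t_1)\leq C(\theta,\beta)$.} Let $m(t)=(\max u(t))^{1-p}$. Comparison with the ODE gives $m(t)\leq m(t_1)+(p-1)(t_1-t)$ for $t\leq t_1$. Suppose that $m(t_1)\to0$ along a sequence of such solutions and times. Among the intervals $(t_1-2\tau,t_1-\tau]$ with $m(t_1)\leq\tau\leq\sqrt{m(t_1)}$, there is a diverging number of disjoint ones. Since $\int_0^{t_1}F^2\leq Ly_0^2$, we can select one on which $\int F^2\to0$.

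Let $t_*$ maximize $(t-t_1+2\tau)/m(t)$ on this interval. The maximum is at least $1/p$. So $\lambda^2=m(t_*)\leq p\tau\to0$, the interval contains $[t_*-\lambda^2/(2p),t_*]$, and there $m\geq\lambda^2/2$. Rescale $u$ by $\lambda$ around a maximum point of $u(t_*)$. By parabolic estimates, a subsequence converges to a static solution in $\R^n$ equal to $1$ at the origin. Lemma~\ref{split} and (a) give, at time $t_*$,
$$
D\leq C_0y^{p+1}+o(1)\leq D/2+o(1),
$$
which contradicts $D\geq\beta$.

\smallskip
{\em Step 3: shooting.} By (d), a solution cannot blow up while it is confined. By (a), it cannot be confined forever. Thus for each $s\in[s_j^-,s_j^+]$ there is a first time $T(s)\geq0$ at which $\Phi=0$ or $y=y_0$, and $T(s_j^\pm)=0$. Suppose that $y(T(s))<y_0$ for all $s$. Then $T$ is continuous, by (c) and continuous dependence on the data. The value of $P-\sigma$ at time $T(s)$ is therefore a continuous function of $s$ which never vanishes and has opposite signs at the endpoints. This is impossible.

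Hence there are solutions $u_j$, confined on $[0,T_j]$, with $y(T_j)=y_0$. By (b),
$$
y(T_j-t)\geq2^{-1-4Lt}y_0\qquad\text{for }0\leq t\leq T_j.
$$
As $y(0)\to0$, we get $T_j\to\infty$. By (a) and (d), the functions $u_j(\cdot,T_j+t)$ are uniformly bounded for $t$ in compact subsets of $(-\infty,0]$. A subsequence converges to a nonnegative ancient solution $u$ with
$$
0<\sigma/n-Ly_0^2\leq E(u(t))\leq\sigma/n.
$$
Constant functions have nonpositive energy, so $u$ is nontrivial, and it is positive by the strong maximum principle. Finally, the limit of (a) shows that $\|u(t)\|_2\to0$ as $t\to-\infty$, while $P(u(t))\geq\sigma-\delta$. Hence $\max_Mu(\cdot,t)\to+\infty$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AS} L.~Ambrosio and H.~M.~Soner, \emph{A measure theoretic approach to higher codimension mean curvature flows}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{25} (1997), 27--49.

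\bibitem{ADHR} A.~Arroyo-Rabasa, G.~De~Philippis, J.~Hirsch and F.~Rindler, \emph{Dimensional estimates and rectifiability for measures satisfying linear PDE constraints}, Geom. Funct. Anal. \textbf{29} (2019), 639--658.

\bibitem{Aubin} T.~Aubin, \emph{\'Equations diff\'erentielles non lin\'eaires et probl\`eme de Yamabe concernant la courbure scalaire}, J. Math. Pures Appl. \textbf{55} (1976), 269--296.

\bibitem{BV} M.-F.~Bidaut-V\'eron, \emph{Initial blow-up for the solutions of a semilinear parabolic equation with source term}, \'Equations aux d\'eriv\'ees partielles et applications, Gauthier-Villars, Paris, 1998, 189--198.

\bibitem{BS} S.~Blatt and M.~Struwe, \emph{An analytic framework for the supercritical Lane--Emden equation and its gradient flow}, Int. Math. Res. Not. (2015), 2342--2385.

\bibitem{CGS} L.~Caffarelli, B.~Gidas and J.~Spruck, \emph{Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math. \textbf{42} (1989), 271--297.

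\bibitem{CM} D.~Castorina and C.~Mantegazza, \emph{Ancient solutions of superlinear heat equations on Riemannian manifolds}, arXiv preprint, August 2017.

\bibitem{CMS} D.~Castorina, C.~Mantegazza and B.~Sciunzi, \emph{A Liouville theorem for superlinear heat equations on Riemannian manifolds}, arXiv:1811.05146.

\bibitem{CDZ} K.-S.~Chou, S.-Z.~Du and G.-F.~Zheng, \emph{On partial regularity of the borderline solution of semilinear parabolic problems}, Calc. Var. Partial Differential Equations \textbf{30} (2007), 251--275.

\bibitem{GK} Y.~Giga and R.~V.~Kohn, \emph{Asymptotically self-similar blow-up of semilinear heat equations}, Comm. Pure Appl. Math. \textbf{38} (1985), 297--319.

\bibitem{HV} E.~Hebey and M.~Vaugon, \emph{Meilleures constantes dans le th\'eor\`eme d'inclusion de Sobolev}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{13} (1996), 57--93.

\bibitem{Itoh} T.~Itoh, \emph{The Besicovitch covering theorem for parabolic balls in Euclidean space}, Hiroshima Math. J. \textbf{48} (2018), 279--289.

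\bibitem{MZ} F.~Merle and H.~Zaag, \emph{Optimal estimates for blowup rate and behavior for nonlinear heat equations}, Comm. Pure Appl. Math. \textbf{51} (1998), 139--196.

\bibitem{MP} E.~Mitidieri and S.~I.~Pohozaev, \emph{A priori estimates and blow-up of solutions to nonlinear partial differential equations and inequalities}, Proc. Steklov Inst. Math. \textbf{234} (2001), 1--362.

\bibitem{MT} H.~Miura and J.~Takahashi, \emph{Critical norm blow-up for the energy supercritical nonlinear heat equation}, arXiv:2310.09750.

\bibitem{PQ} P.~Pol\'a\v cik and P.~Quittner, \emph{Entire and ancient solutions of a supercritical semilinear heat equation}, Discrete Contin. Dyn. Syst. \textbf{41} (2021), 413--438.

\bibitem{PQS} P.~Pol\'a\v cik, P.~Quittner and Ph.~Souplet, \emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems. Part II: Parabolic equations}, Indiana Univ. Math. J. \textbf{56} (2007), 879--908.

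\bibitem{Q16} P.~Quittner, \emph{Liouville theorems for scaling invariant superlinear parabolic problems with gradient structure}, Math. Ann. \textbf{364} (2016), 269--292.

\bibitem{Q21} P.~Quittner, \emph{Optimal Liouville theorems for superlinear parabolic problems}, Duke Math. J. \textbf{170} (2021), 1113--1136.

\bibitem{QS} P.~Quittner and Ph.~Souplet, \emph{Superlinear parabolic problems}, second edition, Birkh\"auser, Cham, 2019.

\bibitem{SZ} J.~Serrin and H.~Zou, \emph{Non-existence of positive solutions of Lane--Emden systems}, Differential Integral Equations \textbf{9} (1996), 635--653.

\bibitem{Sou} Ph.~Souplet, \emph{Morrey spaces and classification of global solutions for a supercritical semilinear heat equation in $\R^n$}, J. Funct. Anal. \textbf{272} (2017), 2005--2037.

\bibitem{Str} M.~Struwe, \emph{A global compactness result for elliptic boundary value problems involving limiting nonlinearities}, Math. Z. \textbf{187} (1984), 511--517.

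\bibitem{SWZ} L.~Sun, J.~Wei and Q.~Zhang, \emph{Bubble towers in the ancient solution of energy-critical heat equation}, Calc. Var. Partial Differential Equations \textbf{61} (2022).

\bibitem{WW1} K.~Wang and J.~Wei, \emph{Analysis of blow-up locus and existence of weak solutions for nonlinear supercritical problems}, Int. Math. Res. Not. (2015).

\bibitem{WW2} K.~Wang and J.~Wei, \emph{Refined blowup analysis and nonexistence of Type II blowups for an energy critical nonlinear heat equation}, arXiv:2101.07186.

\end{thebibliography}

\end{document}
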